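\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Pro}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\amp}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Arm}{Arm}
\DeclareMathOperator{\Fail}{Fail}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A Power-Law Rate in Cardy's Formula and the Exact Half-Plane One-Arm
Amplitude for Critical Bond Percolation on the Square Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
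\maketitle

\begin{abstract}
We prove Cardy's formula with a power-law error for critical bond percolation
on $\Z^2$. In every lattice polygon, the probability that two boundary arcs at
distance $d$ are connected differs from Cardy's value by at most $Cd^{-c}$,
with universal constants. We also show that the half-plane one-arm probability
is $2\sqrt3\,\pi^{2/3}\Gamma(1/3)^{-2}R^{-1/3}(1+O(R^{-c}))$, and that the
driving function of the interface is polynomially close to a Brownian motion.
These results follow from the convergence of Smirnov's parafermionic
observable, which we obtain with an explicit normalization and a power-law
error. The recent qualitative convergence to $\mathrm{SLE}_6$ is an input. We
use it to prove that the defect in the missing Cauchy--Riemann equations decays
with an exponent larger than $1/3$. The normalization comes from the exact
strip formula of Ikhlef, Ponsaing and Zhou.
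\end{abstract}

\tableofcontents

\section{Introduction}

At large scales, critical planar percolation is described by conformally
invariant formulas. A limit theorem does not say how large a lattice domain
must be before these formulas are accurate. By itself, it also determines arm
probabilities only up to a factor $R^{o(1)}$, because the errors made at
successive scales need not be summable. Both questions call for a power-law
rate of convergence.

Let $\Pro$ be Bernoulli bond percolation on $\Z^2$ with parameter $1/2$, and put
\[
 \Pi(\lambda)=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}
 \int_0^\lambda\frac{du}{(u(1-u))^{2/3}},
 \qquad
 \amp=\frac{\sqrt3\,\pi^{2/3}}{\Gamma(1/3)^2}\approx0.5177 .
\]
A \emph{lattice polygon} is the interior of a simple cycle of $\Z^2$. Open
paths in a polygon may use its boundary bonds. We prove two main results.

\begin{theorem}\label{thm:cardy}
There are universal constants $c>0$ and $C<\infty$ with the following
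property. Let $I$ and $J$ be disjoint nontrivial lattice arcs on the boundary
of a lattice polygon $P$, at Euclidean distance $d$. Map $P$ conformally onto
the upper half-plane so that $I$ goes to $[-\infty,0]$ and $J$ goes to
$[1-\lambda,1]$. Then
\[
 \bigl|\Pro(I\longleftrightarrow J\text{ in }P)-\Pi(\lambda)\bigr|\le Cd^{-c}.
\]
\end{theorem}

No regularity of $\partial P$ is assumed. For the second result, let $K$ be a
bounded convex open set containing the origin. Let $\pi_K^+(R)$ be the
probability that an open path in $\Z\times\Z_{\ge0}$ joins the origin to the
complement of $RK$. Let $\varphi_K$ map $K\cap\{\im z>0\}$ conformally onto
the strip $\{0<\im z<\pi\}$, with $K\cap\R$ going onto $\R$.

\begin{theorem}\label{thm:arm}
There is a universal $c>0$ such that
\[
 \pi_K^+(R)=\amp\left(\frac{2|\varphi_K'(0)|}{R}\right)^{1/3}
 \bigl(1+O_K(R^{-c})\bigr).
\]
For the unit disk, $|\varphi_K'(0)|=4$ and
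$\pi_K^+(R)=2\amp R^{-1/3}(1+O(R^{-c}))$.
\end{theorem}

Both are deduced from Theorem~\ref{thm:observable}, which gives the asymptotics
of the parafermionic observable in an arbitrary simply connected lattice
domain. This establishes, for percolation, the convergence conjectured by
Smirnov \cite{Sm2}. Theorem~\ref{thm:driving} gives a power-law rate for the
driving function of the interface.

Cardy's formula \cite{Ca} was proved by Smirnov for site percolation on the
triangular lattice \cite{Sm1}. For that model, power-law rates are due to
Mendelson, Nachmias and Watson \cite{MNW}, to Binder, Chayes and Lei
\cite{BCL}, and, for the interface, to Binder and Richards \cite{BR}. Du, Gao,
Li and Zhuang deduced sharp arm asymptotics, with non-explicit amplitudes
\cite{DGLZ}. These rates rest on an exact colour-switching identity that is not
available for bond percolation.

On the square lattice, Zhou \cite{Zh} completed the proof of an exact strip
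formula of Ikhlef and Ponsaing \cite{IP}, and used it to determine the
half-plane one-arm probability up to constants. A preprint of OpenAI \cite{OAI}
proves Cardy's formula and convergence to $\mathrm{SLE}_6$; see \cite{TYZ,Zh0}
for earlier claims, which we do not use. The limit theorems of \cite{OAI} are
stated without a rate, and its arm estimates carry a factor $R^{o(1)}$. We know
of no earlier rate in Cardy's formula for this model.

Our proof concerns the expectation of $e^{isW}$ on the event that the interface
passes a given vertex with winding $W$. The parafermionic observable is the
case $s=-1/3$. It satisfies half of the discrete Cauchy--Riemann equations
\cite{Sm2,RC,DC}. After summation by parts, the obstruction to holomorphicity
is the same expectation with $s=5/3$. The predicted Gaussian law of the winding
\cite{WW} suggests the exponent $\frac14+\frac34s^2$, so the obstruction should
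be negligible.

Only a strict inequality between two exponents is needed, and such an
inequality can be extracted from a limit theorem that has no rate. We prove a
recursive bound for the oscillating expectations and evaluate it in the
continuum over a large but fixed range of scales. The exact lattice identity
then converts the gap between the exponents into a power-law error. One
constant remains undetermined, and the strip formula identifies it.

Section~2 introduces the domains and observables. Section~3 shows that the
observables are H\"older continuous in the domain. Section~4 proves the
cancellation estimate. Section~5 proves the convergence of the parafermionic
observable. Sections~6 and~7 deduce Theorems~\ref{thm:arm} and~\ref{thm:cardy}.

We use the Russo--Seymour--Welsh (RSW) theorem, the BK inequality, classical
distortion estimates, standard facts about Loewner evolutions, and four results
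stated in Section~\ref{sec:inputs}. Two of these come from the recent preprints
\cite{OAI} and \cite{Zh}. In particular, we do not give an independent proof of
the qualitative convergence. The exponent $c$ that we obtain is small, and we
have not tried to optimize it.

\section{Lattice domains and winding observables}

\subsection{The interface}

We rotate and rescale the lattice as in \cite[Section~5]{Zh}. A vertex $x+iy$
of $\Z+i\Z$ is \emph{black} if $x+y$ is even, and \emph{white} otherwise. A
\emph{tile} is a unit square of this grid. It has a black diagonal and a white
diagonal, and a fair coin selects one of them. The selected black diagonals are
the open bonds. Thus bonds now have length $\sqrt2$. We write
$\Lambda_r=[-r,r]^2$, $\D$ for the unit disk and $\Half$ for the upper
half-plane. Constants $c,C$ may change from line to line.

\begin{definition}
A \emph{lattice domain} is a bounded simply connected domain $\Omega$ whose
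boundary consists, in counterclockwise order, of a tile side $a$, a path of
white diagonals, a tile side $b$, and a path of black diagonals. We call $a,b$
the \emph{gates}, and the two paths the \emph{white and black arcs}. Slits are
allowed, and boundary points are understood as prime ends. A tile is
\emph{free} if its interior lies in $\Omega$. A \emph{free diagonal} is the
selected diagonal of a free tile. A \emph{free path} is a continuous path
contained in free diagonals. It has a single colour.
\end{definition}

The free diagonals and the tile sides cut $\Omega$ into right triangles. In
each triangle, draw the quarter circle that is centred at the right angle and
joins the midpoints of the legs. These arcs form \emph{strands}, which we
orient with black on the left. The \emph{interface} $\gamma$ is the strand from
$a$ to $b$.

After $n$ steps of $\gamma$, remove the visited closed triangles, and let
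$\Omega_n$ be the component containing the rest of $\gamma$. It is a lattice
domain whose free tiles are unexplored. The rest of $\gamma$ is its interface.

Choose a real number $W(a)$ representing the direction of $\gamma$ at $a$, and
continue the direction continuously along $\gamma$. Let $W(e)$ be its value
when $\gamma$ crosses the tile side $e$. The number $e^{iW(e)}$ depends only on
$e$. For a black vertex $v$ and $s\in\R$, put
\begin{gather*}
 X_s(v)=\sum_{e\ni v}\mathbf 1_{\{\gamma\text{ crosses }e\}}e^{isW(e)},
 \qquad \Phi_s(\Omega,v)=\E X_s(v),\\
 F(e)=\E\bigl[\mathbf 1_{\{\gamma\text{ crosses }e\}}e^{-iW(e)/3}\bigr].
\end{gather*}
We omit $v$ when $v=0$. The function $F$ is the parafermionic observable. The
four tile sides at $v$ are crossed in four different directions. Hence
\begin{equation}\label{eq:fourier}
 F(e)=\frac14\sum_{j=-1}^{2}e^{-ijW(e)}\,\Phi_{j-1/3}(\Omega,v),
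 \qquad e\ni v.
\end{equation}

Let $\varphi$ map $\Omega$ conformally onto $\{0<\im z<\pi\}$ and send the
midpoints of $a,b$ to $-\infty,+\infty$. We choose the branch of $\arg\varphi'$
that tends to $-W(a)$ along the normal at the midpoint of $a$. Isotopic simple
arcs with the same endpoints and end directions have the same total turning.
In particular, let $x$ be the midpoint of a boundary diagonal. If $\gamma$
visits the adjacent triangle, then its direction halfway through the visit is
\begin{equation}\label{eq:boundary-phase}
 W(x):=-\arg\varphi'(x).
\end{equation}

\subsection{Marked domains}

A \emph{marked domain} is a triple $D=(f,\alpha,\beta)$. Here $f$ is univalent
on $\D$, with $f(0)=0$ and $f'(0)>0$, and $\alpha\le\beta\le\alpha+2\pi$ are
real. We also write $D$ for $f(\D)$, and set
\[
 \rad D=f'(0),\qquad \theta=\beta-\alpha,\qquad
 \mu=\frac{\alpha+\beta}2,\qquad S(D)=\sin\frac\theta2 .
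\]

A lattice domain containing $0$ is a marked domain, with
$e^{i\alpha},e^{i\beta}$ the preimages of the midpoints of the gates. The lift
$\alpha$ is tied to $W(a)$ by the following rule. Take a simple smooth curve
that enters at $a$ in direction $W(a)$ and ends at $0$. Continue the argument
of its preimage, starting from $\alpha$. We require that the final direction of
the curve be $\pi$ plus the final value of this argument. The rule does not
depend on the curve. A direct calculation gives
\begin{equation}\label{eq:phi-prime}
 \varphi'(0)^{1/3}=\left(\frac{2S(D)}{\rad D}\right)^{1/3}e^{-i(\mu+\pi/2)/3}.
\end{equation}
Rotation by $\pi/2$ adds $\pi/2$ to $\alpha$, $\beta$ and $W$.

\begin{definition}
A marked domain $D'=(g,\alpha',\beta')$ is \emph{$\eta$-close} to
$D=(f,\alpha,\beta)$ if $|\alpha-\alpha'|\le\eta$, $|\beta-\beta'|\le\eta$, and
\[
 f(w)\in D',\qquad |g^{-1}(f(w))-w|\le\eta\qquad\text{for }|w|\le1-\eta .
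\]
\end{definition}

We use the Beurling estimate in the following form; see \cite{Po}. If
$\rad D=\rho$ and $E\subset D$ is connected, then
\begin{equation}\label{eq:beurling}
 \diam f^{-1}(E)\le C\min\left\{\frac{\diam E}{\rho},
 \frac{\rho}{\dist(0,E)}\right\}^{1/2}.
\end{equation}

\begin{lemma}\label{lem:geometry}
Let $D'\subset D$ be marked domains with maps $g$ and $f$. Put $V=f^{-1}(D')$
and $h=g^{-1}\circ f$, and suppose that $V\supset(1-\eps)\D$. Call a point or
prime end of $V$ \emph{shallow} if a curve in $V$ of diameter $O(\eps)$ joins
it to $\{|w|\le1-2\eps\}$.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item One has $|h(w)-w|\le C\eps^{1/2}$ at shallow points. If the marked points
of $V$ are shallow and within $O(\eps)$ of $e^{i\alpha},e^{i\beta}$, and
$S(D)\ge C\eps^{1/2}$, then for suitable lifts each of $D,D'$ is
$C\eps^{1/2}$-close to the other.
\item Suppose that $V$ is a component of what remains of $\D$ after removing
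connected sets of diameter at most $\eps$, each reaching $\partial\D$. Then
every accessible point is shallow.
\item If $\eta$ is small and $|v|\le\eta^3\rad D$, then $D-v$ is $\eta$-close
to $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Schwarz lemma gives $1\le|h(w)/w|\le(1-\eps)^{-1}$ on $(1-\eps)\D$. The
gradient estimate for harmonic functions then gives
$|h(w)-w|\le C\eps\log(1/\eps)$ for $|w|\le1-2\eps$. Apply \eqref{eq:beurling}
to $h^{-1}$ and the joining curve. This proves (i), the estimate for $h^{-1}$
being a consequence of the argument principle.

For (ii), follow a curve in $V$ from the given point to $0$. Suppose that it
attains diameter $20\eps$ before reaching $\{|w|\le1-2\eps\}$. It then crosses
a sector of angle $5\eps$. Follow the bisector of this sector from $0$ until it
meets the crossing. No removed set meets this segment, because the crossing
separates it from $\partial\D$ within the sector. This provides the required
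curve.

For (iii), Koebe's estimates give $f^{-1}(f(w)+v)=w+O(\eta^2)$ when
$|w|\le1-\eta$. The Riemann map of $D-v$ is $f\circ M-v$, where $M$ is a
M\"obius map within $O(\eta^3)$ of the identity.
\end{proof}

We shall compare $\Omega_n$ with the slit domain $\Omega\setminus\gamma[0,n]$.
Suppose that the latter has large radius $\rho$ and that its value of $S$ is
bounded below. By \eqref{eq:beurling}, part (ii) applies with
$\eps=C\rho^{-1/2}$. The origin lies in $\Omega_n$, since all other components
have a boundary of one colour. Thus the two domains are $C\rho^{-1/4}$-close.
Their lifts are compatible, because both can be computed from the same curve
issued from the tip.

\subsection{Results used from the literature}\label{sec:inputs}

\begin{enumerate}\renewcommand{\labelenumi}{(I\arabic{enumi})}
\item \cite[Section~1]{OAI}. Approximate a bounded Jordan domain with marked
boundary points by lattice polygons of vanishing mesh, so that the marked
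boundary parametrizations converge uniformly. With four marks, the crossing
probability converges to Cardy's formula. With two marks, the interface
converges in law to chordal $\mathrm{SLE}_6$, uniformly up to
reparametrization.

\item \cite[Corollary~1.7]{KS}. For percolation interfaces, convergence in law
of the uniformized curves implies convergence in law of their driving
functions, locally uniformly in time. The crossing hypothesis of \cite{KS}
holds by RSW.

\item \cite[Appendix~B, by Garban]{SS}. The probability of four alternating
arms from $\Lambda_r$ to $\partial\Lambda_R$ is at most $Cr/R$.

\item \cite{IP}, \cite[Section~4]{Zh}. Let $L=2m-1$. In the strip
$0\le x\le L$, join by an exterior arc the two boundary tile sides at each
vertex $(0,2j)$ and at each vertex $(L,2j)$. The unique infinite strand uses a
given one of these arcs with probability
\[
 \widehat p_L=\frac34\left[\frac{\Gamma(4/3)}{\Gamma(7/6)}
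 \frac{\Gamma(m+1/6)}{\Gamma(m+1/3)}\right]^2 .
\]
\end{enumerate}
Since $\Gamma(1/6)=2^{-1/3}(3/\pi)^{1/2}\Gamma(1/3)^2$, the last formula gives
\begin{equation}\label{eq:strip-limit}
 L^{1/3}\,\widehat p_L\longrightarrow\frac{2\pi}{\Gamma(1/3)^2}.
\end{equation}
The input (I1) is used only in Lemma~\ref{lem:third} and
Proposition~\ref{prop:cancel}.

\section{Stability under a change of domain}

\subsection{Arms near a rough boundary}

Let $\Omega=(f,\alpha,\beta)$ be a lattice domain of radius $\rho$. We use the
\emph{logarithmic coordinate} $\zeta\mapsto f(e^{i\zeta})$, which identifies
$\Half$ with the universal cover of $\Omega\setminus\{0\}$. By
\eqref{eq:beurling}, tiles at bounded height have diameter $O(\rho^{-1/2})$ in
this coordinate.

For $x\in\R$, let $\Arm(x;r_1,r_2)$ be the event that a free path of either
colour crosses the half-annulus $r_1\le|\zeta-x|\le r_2$. We call $\nu>0$
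\emph{admissible} if, uniformly over lattice domains and $x$,
\begin{equation}\label{eq:admissible}
 \Pro(\Arm(x;r_1,r_2))\le C_\nu(r_1/r_2)^\nu,
 \qquad \rho^{-1/3}\le r_1<r_2\le1 .
\end{equation}
In the next three lemmas we may assume that $\rho$ is large. Tiles are then
much smaller than all the scales involved.

\begin{lemma}\label{lem:rsw}
Some $\nu_0>0$ is admissible.
\end{lemma}

\begin{proof}
We use an extremal-length argument, as in \cite{KS}. Let $r_2=Lr_1$, and
consider the image of the half-annulus in $\Omega$. The crosscuts joining its
two sides on $\partial\Omega$ have extremal length $\pi/\log L$. Let $\delta$
be the infimum of their Euclidean lengths. By \eqref{eq:beurling},
$\delta\ge1$.

A crossing of Euclidean diameter $\Delta$ meets all these crosscuts. Use the
indicator of its $\delta$-neighbourhood as a metric. This gives
\[
 \frac{\pi}{\log L}\ge\frac{\delta^2}{\pi(\Delta+\delta)^2}.
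\]
Thus $\Delta/\delta$ is large when $L$ is large. The crossing also meets a
fixed crosscut of length at most $2\delta$. By RSW, its probability is at most
$1/2$ for a universal $L$. Multiply this bound over separated half-annuli.
\end{proof}

Fix $K\ge10$ so that the bound \eqref{eq:admissible} for $\nu_0$ is at most
$1/2$ when $r_2/r_1=K/6$. For $\rho^{-1/3}\le\eta\le\ell\le1/K$, put
\[
 Q=[x-\ell,x+\ell]\times[0,\eta],\qquad
 B=\{\zeta\in\overline\Half:|\zeta-x|\le K\ell\}.
\]
Consider the free paths in $B$ that go from $Q$ to the semicircle of $B$. Let
$\Fail(x,\ell,\eta)$ be the event that one of them cannot be joined to $\R$ by
a curve in $B$ avoiding the free diagonals of the opposite colour.

\begin{lemma}\label{lem:extension}
If $\nu$ is admissible, then $\Pro(\Fail(x,\ell,\eta))\le C(\eta/\ell)^\nu$.
\end{lemma}

\begin{proof}
We may assume that $\ell>3\eta$ and that the path is black. Let $\Gamma_1$ be
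the leftmost black crossing of $B\setminus Q$, from $Q$ to the semicircle. Let
$\Gamma_{j+1}$ be the leftmost one that is disjoint from $\Gamma_j$ and lies to
its right. Every black crossing meets some $\Gamma_j$. By the BK inequality and
the choice of $K$, the expected number of paths $\Gamma_j$ is at most one.

Condition on $\Gamma_1,\ldots,\Gamma_j$, and suppose that $\Gamma_j$ does not
touch $\R$. Extend it vertically from its endpoint on $\partial Q$ to a point
$x'\in\R$. Let $A$ be the part of the half-annulus
$3\eta\le|\zeta-x'|\le\ell$ lying to the right of the extended path.

The conditioning involves only tiles whose black diagonal has an interior point
on $\Gamma_j$, or to its left in $B\setminus Q$. None of them contributes a
white free diagonal to $A$, since such a diagonal cannot cross $\Gamma_j$.
Therefore the conditional probability that a white free path crosses $A$ is at
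most $\Pro(\Arm(x';3\eta,\ell))\le C(\eta/\ell)^\nu$. If there is no such path,
planar duality gives a curve in $A$ from $\Gamma_j$ to $\R$ that avoids the
white free diagonals. Sum over $j$.
\end{proof}

\begin{lemma}\label{lem:third}
Every $\nu\in(0,1/3)$ is admissible.
\end{lemma}

\begin{proof}
Fix a large $L$ and a small $\eps$, and let
$\rho^{-1/3}/\eps\le r\le1/(2L)$. Consider the quadrilateral
\[
 A=\{r\le|\zeta-x|\le Lr,\ \im\zeta\ge\eps r\}.
\]
The maps $\zeta\mapsto f(e^{i(x+r\zeta)})$ are univalent on the half-disk of
radius $3L$. Their derivatives at $i$ have modulus at least $c\rho r^2$, which
tends to infinity with $\rho$. After translation and rescaling they form a
normal family. Along subsequences, the image of $A$ therefore converges to a
piecewise analytic Jordan quadrilateral, while the mesh tends to zero.

Apply (I1) to a slightly longer and thinner quadrilateral. With probability at
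least $1-CL^{-1/3}-o(1)$, a black free path in $A$ joins its two horizontal
sides. The error tends to zero uniformly as $\rho\to\infty$.

Cover these two sides by $O(L)$ rectangles $Q$ with $\ell=r/(4K)$ and
$\eta=\eps r$. By Lemmas~\ref{lem:rsw} and~\ref{lem:extension}, the black path
can be joined to $\R$ near both ends, except with probability
$CL\eps^{\nu_0}$. It then blocks all white free paths from radius $r/2$ to
radius $2Lr$. The colours may be exchanged. Choosing $\eps$ in terms of $L$, we
obtain
\[
 \Pro(\Arm(x;r/2,2Lr))\le CL^{-1/3}
\]
for large $\rho$, with $C$ independent of $L$. Now fix $L$ such that
$CL^{-1/3}\le(8L)^{-\nu}$, and multiply over values of $r$ in geometric
progression with ratio $8L$. The omitted scales cost a constant factor.
\end{proof}

\subsection{The pattern outside a box}

Suppose that all tiles of $\Lambda_r$ are free, where $r\ge1$ is an integer.
The strands outside $\Lambda_r$ pair up the gates and the tile sides of
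$\partial\Lambda_r$. The \emph{exterior pattern} is empty if $\gamma$ does not
reach $\Lambda_r$. Otherwise it is this pairing, lifted to the universal cover.
Lifts of points of $\partial\Lambda_r$ are labelled by their arguments, and
lifts of the gates by their order relative to $\alpha$.

The turning of an exterior strand is determined by its lifted endpoints.
Consequently the conditional expectation of $X_s$, given the tiles outside
$\Lambda_r$, is a function of the exterior pattern. This function does not
depend on $\Omega$. Define
\[
 m_s(r)=\sup\bigl|\E[X_s\mid\text{tiles outside }\Lambda_r]\bigr|,
\]
where the supremum is over all such domains and exterior configurations. The
function $m_s$ is nonincreasing and at most $4$.

\begin{proposition}\label{prop:stability}
Let $0<\nu<1/3$, and let $D$ be a marked domain of radius $\rho\ge100r$.
Suppose that the lattice domains $\Omega_1,\Omega_2$ are $\eta$-close to $D$,
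where $\rho^{-1/4}\le\eta\le1/10$. Then
\begin{align}
 |\Phi_s(\Omega_1)-\Phi_s(\Omega_2)|&\le C_\nu\,\eta^\nu m_s(r),
 \label{eq:stability}\\
 |\Phi_s(\Omega_1)|&\le C_\nu\,(S(D)+\eta)^\nu m_s(r).\label{eq:small-gap}
\end{align}
\end{proposition}

\begin{proof}
If $\gamma$ reaches $\Lambda_r$, free paths join $\partial\Lambda_r$ to both
arcs. The shorter arc has length $O(S(D)+\eta)$ in the logarithmic coordinate.
Thus \eqref{eq:small-gap} follows from Lemma~\ref{lem:third}.

For \eqref{eq:stability}, we may now assume that $\eta$ is small and that
$S(D)\ge\eta$. Write $D=(f,\alpha,\beta)$. The angles $\alpha,\beta$ divide the
curve $f(\{|w|=1-3\eta\})$ into two arcs. Choose a lattice domain $U$ whose
arcs follow these within a bounded distance. All tiles meeting $\overline U$
are free in $\Omega_1$ and $\Omega_2$. We use the same configuration in the
three domains. It suffices to show that $U$ and $\Omega=\Omega_1$ have the same
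exterior pattern, except with probability $C\eta^\nu\log(1/\eta)$. The
logarithm is absorbed by varying $\nu$.

We work in the logarithmic coordinate of $\Omega$ and ignore the tiles of
$\Lambda_r$. Each lifted arc of $U$ lies within $6\eta$ of the corresponding
lifted arc of $\Omega$. Let $M\subset\R$ be the set of lifted marked points.
Cover the real points at distance at least $30K\eta$ from $M$ by intervals
\[
 [x_j-\ell_j,x_j+\ell_j],\qquad \ell_j=\dist(x_j,M)/(4K)\ge6\eta .
\]
We take the cover periodic, with boundedly many intervals per period in each
dyadic range of lengths. Let $Q_j$ be the rectangle of height $6\eta$ above the
$j$th interval.

Call a free path \emph{inner} if it starts on $\partial\Lambda_r$. We exclude
two events:
\begin{enumerate}\renewcommand{\labelenumi}{(\alph{enumi})}
\item an inner path comes within $50K\eta$ of $M$;
\item for some $j$, an inner path meets $Q_j$ and $\Fail(x_j,\ell_j,6\eta)$
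occurs.
\end{enumerate}
The first has probability at most $C\eta^\nu$. In the second, the inner path
contains an arm from radius $10K\ell_j$ to radius $1$ about the point of $M$
nearest to $x_j$, provided that $10K\ell_j<1$. This arm is independent of the
failure event. Each $j$ thus contributes at most
$C\ell_j^\nu(\eta/\ell_j)^\nu=C\eta^\nu$, and there are $O(\log(1/\eta))$
values of $j$ per period.

A \emph{terminal} is a lifted vertex of $\partial\Lambda_r$ or a lifted arc.
Two terminals of one colour are \emph{connected} if they are joined by free
paths and arcs of that colour. They are \emph{linked} if one of them is a
vertex and a single free path joins them. The interface reaches $\Lambda_r$
exactly when arcs of both colours are linked to vertices. In that case, two
different arcs of one colour are separated by a link of the other colour. The
links then generate all connections, and the connections determine the pattern.
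It is therefore enough to prove that terminals linked in one of $U,\Omega$ are
connected in the other.

Let $\Gamma$ be a free path of $U$ joining two different terminals. Suppose
that it ends at a point $z$ of an arc. Let $\sigma$ be the shortest segment
from $z$ to the corresponding arc of $\Omega$. We claim that one of the
following holds.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item No inner path meets $\sigma$.
\item The path $\Gamma$ is connected to that arc of $\Omega$.
\end{enumerate}
Suppose that (i) fails. Since (a) is excluded, $\sigma$ lies in a rectangle
$Q_j$ based on that arc. The path $\Gamma$ leaves the half-disk of radius
$K\ell_j$ about $x_j$, because it reaches another terminal. Since (b) is
excluded, a curve avoiding the diagonals of the opposite colour joins $\Gamma$
to the arc. Such a curve can be deformed into a path of the colour of
$\Gamma$. This proves the claim.

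If $\Gamma$ is a link of $U$, it is itself inner, so (ii) holds. Hence
terminals linked in $U$ are connected in $\Omega$.

Conversely, suppose that two terminals, say white ones, are not connected in
$U$. By planar duality, they are separated by the lift of a black free circuit
or by a black free path joining two different black terminals. A circuit also
separates them in $\Omega$. In the other case, extend the path at each end
lying on an arc, by $\sigma$ in case (i) and by the black connection in case
(ii). The resulting set separates the two terminals in $\Omega$, and no white
inner path meets it. They are therefore not linked in $\Omega$.
\end{proof}

\section{Cancellation in the winding phase}

Let $n_s(r)$ be the supremum of $|\Phi_s(\Omega)|$ over lattice domains in
which all tiles of $\Lambda_r$ are free and both gates lie on
$\partial\Lambda_r$. Such domains have radius between $r$ and $6r$. We first
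reduce general exterior patterns to these domains. The exploration is similar
to the construction of faces in \cite{GPS}.

\begin{lemma}\label{lem:recursion}
For all integers $r,k\ge1$,
\[
 m_s(2^kr)\le C\sum_{j=1}^k2^{-j}n_s(2^{k-j}r)+C2^{-k}m_s(r).
\]
\end{lemma}

\begin{proof}
Put $r_j=2^{k-j}r$ and condition on the tiles outside $\Lambda_{r_0}$. At stage
$j$, follow every strand inwards from $\partial\Lambda_{r_0}$ until it returns
there or reaches $\partial\Lambda_{r_j}$. Let $N_j$ be the number that reach
$\partial\Lambda_{r_j}$. It is even, and (I3) gives
$\Pro(N_j\ge4)\le C2^{-j}$. Stop at the first $j$ with $N_j\le2$.

If $\gamma$ does not reach $\Lambda_{r_j}$, then $X_s=0$. Otherwise, remove the
visited triangles. The component containing the origin is a lattice domain,
whose gates are the ends of the two strands. Its free tiles are unexplored, and
the winding at its entrance is known. The conditional expectation of $X_s$ has
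modulus at most $n_s(r_j)$. If we have not stopped by stage $k$, we reveal all
tiles outside $\Lambda_r$ and use the bound $m_s(r)$.
\end{proof}

We next show that a radial Loewner chain forgets its initial shape. The
equation is
\begin{equation}\label{eq:loewner}
 \partial_tf_t(w)=-wf_t'(w)\,p(w,\alpha_t),\qquad
 p(w,\alpha)=\frac{e^{i\alpha}+w}{e^{i\alpha}-w}.
\end{equation}

\begin{lemma}\label{lem:contraction}
Let $f_t,g_t$ solve \eqref{eq:loewner} on $[0,T]$ with continuous driving
functions satisfying $|\alpha_t-\alpha_t'|\le2e^{-t}$. The initial maps are
arbitrary univalent maps fixing $0$, with $f_0'(0)=g_0'(0)>0$. There is a
universal $C_0$ such that, if $\eta=C_0e^{-T/3}<1/2$, then $f_T(w)\in g_T(\D)$
and $|g_T^{-1}(f_T(w))-w|\le\eta$ for $|w|\le1-\eta$.
\end{lemma}

\begin{proof}
Normalize $f_0'(0)=1$. By the maximum principle, it suffices to consider
$|w|=1-\eta$. Put $h_t=f_t^{-1}(f_T(w))$ and $y_t=-\log|h_t|$. Then
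$\dot h_t=h_tp(h_t,\alpha_t)$, and
\[
 -\dot y_t=\frac{1-|h_t|^2}{|e^{i\alpha_t}-h_t|^2}\ge\tanh\frac{y_t}2 .
\]
It follows that $1-|h_t|\ge c\min\{1,\eta e^{(T-t)/2}\}\ge ce^{-t}$. In
particular, $|e^{i\alpha_t'}-h_t|\ge c|e^{i\alpha_t}-h_t|$.

The distortion theorem for univalent functions with a pole gives
\begin{equation}\label{eq:sigma-distortion}
 1-|z|^2\le e^{-t}\bigl|z^2(1/g_t)'(z)\bigr|\le(1-|z|^2)^{-1}.
\end{equation}
Moreover,
\[
 \frac{d}{dt}\frac1{g_t(h_t)}
 =(1/g_t)'(h_t)\,
 \frac{2h_t^2\,(e^{i\alpha_t'}-e^{i\alpha_t})}
 {(e^{i\alpha_t}-h_t)(e^{i\alpha_t'}-h_t)} .
\]
The modulus of this derivative is at most $C|\dot y_t|(1-|h_t|^2)^{-2}$. This
is bounded when $y_t\ge1$, and its integral over the remaining times is at most
$C/\eta$. By Koebe's theorem and the maximum principle, $|1/f_0-1/g_0|\le8$ on
$\D$. Since $f_0(h_0)=f_T(w)$ and $h_T=w$, we conclude that
\[
 |1/f_T(w)-1/g_T(w)|\le C(1+T+1/\eta).
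\]
By \eqref{eq:sigma-distortion} and Koebe's theorem, the image under $1/g_T$ of
the disk of radius $\eta/2$ about $w$ contains the disk of radius
$e^T\eta^2/8$ about $1/g_T(w)$. For large $C_0$, this disk contains
$1/f_T(w)$.
\end{proof}

\begin{proposition}\label{prop:cancel}
Let $|s|\le2$ and $x<x_s:=\min\{\frac14+\frac34s^2,\frac{13}{36}\}$. Then
$m_s(r)\le C_{s,x}\,r^{-x}$. In particular,
\begin{equation}\label{eq:cancel}
 m_{-1/3}(r)\le r^{-1/3+o(1)},\qquad
 m_s(r)\le Cr^{-7/20}\quad\text{for }s\in\{-\tfrac43,\tfrac23,\tfrac53\}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $m_s$ never vanishes. Choose $x'\in(x,x_s)$ and $\nu<1/3$
with $x'<\frac14+\frac\nu3$.

\smallskip\noindent\emph{Step 1: a limiting observable.}
Let $r\to\infty$ along any sequence. Write $\Omega^{(r)}\to D$ if the Riemann
maps of the lattice domains $\Omega^{(r)}$, divided by $200r$, converge locally
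uniformly to that of $D$, and the angles converge. Then $\Omega^{(r)}$ is
eventually $\eta$-close to $200rD$, for every $\eta>0$. Every marked domain is
such a limit.

Use a diagonal argument on a countable dense set of marked domains, together
with Proposition~\ref{prop:stability}. We obtain a subsequence and a continuous
function $u$ on the marked domains of radius at least one such that
\begin{equation}\label{eq:u-limit}
 \Phi_s(\Omega^{(r)})/m_s(r)\longrightarrow u(D)
 \qquad\text{whenever }\Omega^{(r)}\to D .
\end{equation}
It has the following properties, with constants independent of the
subsequence.
\begin{enumerate}\renewcommand{\labelenumi}{(\alph{enumi})}
\item $|u(D)|\le\min\{1,CS(D)^\nu\}$.
\item $|u(D)-u(D')|\le C\eta^\nu$ if $D'$ is $\eta$-close to $D$.
\item Rotating $D$ by $\pi/2$ multiplies $u(D)$ by $e^{is\pi/2}$.
\end{enumerate}
We shall prove that
\begin{equation}\label{eq:u-decay}
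 |u(D)|\le C(\rad D)^{-x'} .
\end{equation}
By (a) and continuity, we may assume that $D$ has an analytic Jordan boundary,
that $S(D)>0$, and that $\rad D=e^T$ with $T\ge2$.

\smallskip\noindent\emph{Step 2: the martingale identity.}
Let $D_t=(f_t,\alpha_t,\beta_t)$ start from $D$ and solve \eqref{eq:loewner},
with
\[
 d\alpha_t=\sqrt6\,dB_t,\qquad d\beta_t=\cot(\theta_t/2)\,dt .
\]
Let $\tau$ be the first zero of $S_t=S(D_t)$. Up to time $\tau$, this is
chordal $\mathrm{SLE}_6$ in $D$, parametrized by conformal radius \cite{LSW1}.

Approximate $200rD$ by polygons as in (I1). Explore the interface until the
rescaled slit domain has radius one or has $S\le\eps$. The sequence
$\Phi_s(\Omega_n)/m_s(r)$ is a martingale bounded by one up to this time. By
(I1), (I2) and Lemma~\ref{lem:geometry}, the stopped lattice domain converges
in law to the correspondingly stopped $D_t$. Use \eqref{eq:u-limit}, and then
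let $\eps\to0$ with the help of (a). This gives
\[
 u(D)=\E[u(D_T);\tau>T].
\]

By It\^o's formula, $e^{t/4}S_{t\wedge\tau}^{1/3}$ is a martingale. Let
$\widetilde\E$ denote expectation after weighting by it. Then
\begin{equation}\label{eq:tilt}
 u(D)=e^{-T/4}S_0^{1/3}\,\widetilde\E\bigl[u(D_T)S_T^{-1/3}\bigr].
\end{equation}
Girsanov's theorem gives, for a Brownian motion $\widetilde B$ under the new
law,
\begin{equation}\label{eq:sde}
 d\theta_t=2\cot(\theta_t/2)\,dt-\sqrt6\,d\widetilde B_t,
 \qquad d\mu_t=\tfrac12\sqrt6\,d\widetilde B_t .
\end{equation}
Thus $\mu_t$ is Gaussian with variance $3t/2$. The process $\theta$ is a radial
Bessel process that stays in $(0,2\pi)$. Its invariant density is proportional
to $\sin^{4/3}(\theta/2)$. The Gegenbauer expansion of its kernel bounds the
density at times $t\ge1$ by $C\sin^{4/3}(\theta/2)$. Hence, for every starting
point,
\begin{equation}\label{eq:moment}
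 \widetilde\E\,S_t^{-4/3}\le C,\qquad t\ge1 .
\end{equation}
The drift of $\theta$ has derivative at most $-1$. Two solutions with the same
noise therefore approach each other at least as fast as $e^{-t}$.

\smallskip\noindent\emph{Step 3: forgetting the past.}
Put $N=\lfloor T\rfloor-1$. For $0\le j\le N$, start a new chain $D^j$ at time
$j$ from the disk of radius $e^{T-j}$, with mean angle $\mu_j$ and gap
$\theta=\pi$. Let it evolve by \eqref{eq:loewner} and \eqref{eq:sde}, with the
same $\widetilde B$. Let $D^{-1}$ be the original chain. Set
\[
 Y_j=u(D_T^j)\,S(D_T^j)^{-1/3}\quad(-1\le j\le N),\qquad Y_{N+1}=0 .
\]

On $[j+1,T]$, the angles of the chains $j$ and $j+1$ differ by at most
$2e^{-(t-j-1)}$. Lemma~\ref{lem:contraction} and (b) give, for $j<N$,
\begin{equation}\label{eq:increment}
 |Y_j-Y_{j+1}|\le Ce^{-\nu(T-j)/3}
 \bigl(S(D_T^j)^{-4/3}+S(D_T^{j+1})^{-4/3}\bigr).
\end{equation}
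For $j=N$, the same bound holds without the last term.

Now let $j\ge1$, and condition on the increments of $\widetilde B$ after time
$j$. They determine the right-hand side of \eqref{eq:increment}. The difference
$Y_j-Y_{j+1}$ becomes a bounded function $y(\mu_j)$. By (c), it satisfies
$y(\mu+\pi/2)=e^{is\pi/2}y(\mu)$. Its Fourier frequencies lie in $s+4\Z$. Since
$\mu_j$ is Gaussian and independent of the conditioning,
\[
 |\widetilde\E\,y(\mu_j)|\le\sup|y|\sum_{n\in s+4\Z}e^{-3n^2j/4}
 \le Ce^{-3s^2j/4}\sup|y| .
\]
For $j=-1,0$ we use \eqref{eq:increment} directly. With \eqref{eq:moment}, this
yields
\[
 |\widetilde\E\,Y_{-1}|\le C\sum_{j=0}^Ne^{-3s^2j/4}e^{-\nu(T-j)/3}
 \le Ce^{-(x'-1/4)T}.
\]
Substitution in \eqref{eq:tilt} proves \eqref{eq:u-decay}.

\smallskip\noindent\emph{Step 4: return to the lattice.}
Fix $i$ with $2^i\ge200$, and take domains that nearly attain $n_s(2^ir)$. We
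may choose their lifts with $\alpha\in[0,2\pi)$. Along subsequences they
converge to marked domains of radius at least $2^i/200$. Therefore
\eqref{eq:u-limit} and \eqref{eq:u-decay} give
\[
 \limsup_{r\to\infty}\frac{n_s(2^ir)}{m_s(r)}\le C2^{-ix'} .
\]
For smaller $i\ge0$ this is trivial. Lemma~\ref{lem:recursion} now gives
\[
 \limsup_{r\to\infty}\frac{m_s(2^kr)}{m_s(r)}\le C2^{-kx'},
\]
with $C$ independent of $k$. Fix $k$ such that $C2^{-kx'}<2^{-kx}$. Then
$m_s(2^kr)\le2^{-kx}m_s(r)$ for all large $r$. Iteration and monotonicity
complete the proof.
\end{proof}

\section{The parafermionic observable}

\begin{theorem}\label{thm:observable}
There are universal constants $c>0$ and $C<\infty$ with the following
property. Let $\Omega$ be a lattice domain, $v\in\Omega$ a black vertex, and
$e$ a tile side at $v$. Then
\[
 \bigl|F(e)-\amp\,\varphi'(v)^{1/3}\bigr|\le C\dist(v,\partial\Omega)^{-1/3-c}.
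\]
\end{theorem}

With tiles of side $\delta$, it follows that
$\delta^{-1/3}F\to\amp(\varphi')^{1/3}$ locally uniformly whenever the marked
domains converge. By \eqref{eq:fourier} and \eqref{eq:cancel}, it suffices to
prove the theorem with $\frac14\Phi_{-1/3}(\Omega,v)$ in place of $F(e)$.

\subsection{Summation by parts}

Put $J(e)=\E[\mathbf 1_{\{\gamma\text{ crosses }e\}}e^{2iW(e)/3}]$, and regard
it as a flow across $e$ in the direction of the strands. This flow is conserved
in each free tile \cite{Sm2,RC,DC}. We recall the reason.

Fix the other tiles, and suppose that $\gamma$ first enters the given tile in
direction $W$. In one of its two states, $\gamma$ visits it once and leaves in
direction $W+\pi/2$, say. In the other state, $\gamma$ leaves in direction
$W-\pi/2$, returns in direction $W+\pi$, and leaves in direction $W+\pi/2$. The
total inflow minus outflow is proportional to
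\[
 (1-e^{i\pi/3})+(1-e^{-i\pi/3}+e^{2i\pi/3}-e^{i\pi/3})=0 .
\]
The mirror-image case gives the complex conjugate.

For the midpoint $x$ of a boundary diagonal, let $p(x)$ be the probability that
$\gamma$ visits the adjacent triangle. Put $\sigma(x)=1$ on the black arc and
$\sigma(x)=-1$ on the white arc. The inflow minus outflow of this triangle is
\[
 \sigma(x)p(x)e^{2iW(x)/3}(e^{i\pi/6}-e^{-i\pi/6})
 =i\sigma(x)p(x)e^{2iW(x)/3}.
\]

\begin{lemma}\label{lem:parts}
Let $\Omega$ be a Jordan lattice domain, and let $G\in C^2(\overline\Omega)$
vanish within distance $3$ of the gates. Then
\begin{multline*}
 \sum_v\bigl(\bar\partial G(v)\,\Phi_{-1/3}(\Omega,v)
 +\partial G(v)\,\Phi_{5/3}(\Omega,v)\bigr)\\
 =i\sum_x\sigma(x)p(x)e^{2iW(x)/3}G(x)
 +O\Bigl(\sum_v\sup_{|z-v|\le1}|\nabla^2G(z)|\Bigr),
\end{multline*}
where $v$ ranges over the black vertices of $\overline\Omega$.
\end{lemma}

\begin{proof}
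Let $e^-$ and $e^+$ be the centres of the tiles before and after $e$, so that
$e^+-e^-=e^{iW(e)}$. By conservation, $\sum_eJ(e)(G(e^+)-G(e^-))$ equals the
boundary sum. Expand $G$ at the black endpoint $v$ of $e$. To first order, the
difference is $\partial G(v)e^{iW(e)}+\bar\partial G(v)e^{-iW(e)}$.
\end{proof}

\subsection{Reduction to a polygon}

Define
\[
 k(\Omega,v)=\frac{\Phi_{-1/3}(\Omega,v)}{4\varphi'(v)^{1/3}} .
\]
This ratio does not depend on the lift $W(a)$. It is invariant under
colour-preserving translations and rotations. Suppose that $\Omega_1,\Omega_2$
are $\eps$-close to a domain $D$ of radius $\rho$, where $\eps\ge\rho^{-1/4}$
is small and $S(D)\ge\eps^{1/2}$. Then \eqref{eq:phi-prime},
\eqref{eq:stability} with $\nu=1/4$, and \eqref{eq:cancel} give
\begin{equation}\label{eq:k-stability}
 |k(\Omega_1,0)-k(\Omega_2,0)|\le\eps^{1/4}S(D)^{-2/3}\rho^{o(1)} .
\end{equation}

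Let $h>0$ be a small constant, chosen in Lemma~\ref{lem:constant}. For large
$\rho$, put $\eta=\rho^{-h}$. We write $A\lesssim B$ if $A\le\eta^{-C}B$, with
$C$ independent of $h$. Call $\Omega=(f,\alpha,\beta)$ \emph{regular at scale
$\rho$} if
\[
 \rho\le\rad\Omega\le10\rho,\qquad S(\Omega)\ge\eta^{1/10}.
\]

We replace such a domain by a polygon with long sides. Let $\ell$ be the
multiple of $2\sqrt2$ nearest to $\eta^3\rho$. Take a square grid of mesh
$\ell$ whose lines consist of black diagonals. Form the union of its closed
squares that meet $E=f(\{|w|\le1-\eta\})$, and fill the holes. The result is a
Jordan polygon.

Follow the images of the radii of angles $\alpha$ and $\beta$ until they leave
this polygon. Place the gates in the middles of the two grid sides so reached.
Move the boundary from $a$ to $b$ outwards by half a bond, onto white
diagonals. This defines a Jordan lattice domain $P$. Let $v'$ be a black vertex
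at distance $\eta\ell+O(1)$ from $b$, in the direction of the inward normal of
the grid side. We make the choices near $b$ by a fixed rule.

Koebe's estimates give $\diam P\le C\eta^{-2}\rho$, so $P$ has $\lesssim1$
corners. They also show that the squares meeting $E$ have preimages of diameter
$O(\eta^2)$. By Lemma~\ref{lem:geometry}(i), $P$ is $C\eta^{1/2}$-close to
$\Omega$. Hence \eqref{eq:k-stability} gives
\begin{equation}\label{eq:to-polygon}
 |k(\Omega,0)-k(P,0)|\le\eta^{1/8-1/15}\rho^{o(1)} .
\end{equation}
Finally, one can go from $0$ to $v'$ along the image of a radius in $E$ and
then through a bounded number of grid squares. Their hyperbolic distance in $P$
therefore lies between $1$ and $C\log(1/\eta)$.

\subsection{The boundary-value problem}

\begin{lemma}\label{lem:constant}
If $h$ is small enough, then $|k(P,0)-k(P,v')|\le C\rho^{-c}$.
\end{lemma}

\begin{proof}
Put $v_1=0$ and $v_2=v'$. Let $\psi=e^\varphi:P\to\Half$, normalized by
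$|\psi(0)|=1$, and let $\omega_j=\psi(v_j)$. Then $\im\omega_1=S(P)$. By the
bounds on the hyperbolic distance, the quantities $|\omega_j|$,
$1/\im\omega_j$ and $1/|\omega_1-\omega_2|$ are all $\lesssim1$.

For $d_1=-d_2\in\{1,i\}$, define
\[
 q(\omega)=\sum_{j=1}^2\left(\frac{d_j\omega_j}{\omega-\omega_j}
 +\frac{\overline{d_j\omega_j}}{\omega-\overline{\omega_j}}\right),
 \qquad H=(\varphi')^{2/3}\,q\circ\psi .
\]
The function $q$ is real on $\R$ and vanishes at $0$ and $\infty$. By
\eqref{eq:boundary-phase}, $e^{2iW(x)/3}H(x)$ is real on both arcs. The
function $H$ has two poles in $P$, with residue $d_j\varphi'(v_j)^{-1/3}$ at
$v_j$.

Let $Z$ consist of $v_1,v_2$ and the corners of $P$, together with the gates.
Put $\delta(z)=\dist(z,Z)$. The map $\psi$ extends by reflection across the
straight sides. Hence \eqref{eq:beurling} and Cauchy's estimate give
\[
 \frac{|\psi'|}{1+|\psi|^2}\lesssim(\rho\delta)^{-1/2}.
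\]
At distance at least $\eta\ell/2$ from the poles,
$|q\circ\psi|\lesssim|\psi|/(1+|\psi|^2)$. Since $\varphi'=\psi'/\psi$, it
follows that
\begin{equation}\label{eq:H-corner}
 |H|\lesssim(\rho\delta)^{-1/3}
\end{equation}
in this region. Using Koebe's estimates near the poles, we obtain everywhere
\begin{equation}\label{eq:H-crude}
 |H^{(n)}|\lesssim\rho^{1/3}\delta^{-1-n},\qquad n=0,1,2 .
\end{equation}

Put $t=\rho^{1-1/200}$, which is much smaller than $\eta\ell$ for small $h$.
Let $\chi$ be a real cutoff that vanishes on $\{\delta\le t\}$, equals one on
$\{\delta\ge2t\}$, and satisfies $|\nabla^n\chi|\le Ct^{-n}$. Apply
Lemma~\ref{lem:parts} to $G=\chi H$. The boundary sum is purely imaginary. We
estimate the other terms.

By \eqref{eq:H-crude}, the Taylor error is $\lesssim(\rho/t)^3\rho^{-2/3}$. By
\eqref{eq:cancel},
\[
 \sum_v|\partial G(v)\Phi_{5/3}(P,v)|
 \lesssim\rho^{1/3}t^{-2}\sum_v(1+\dist(v,\partial P))^{-7/20}
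 \lesssim(\rho/t)^2\rho^{-1/60}.
\]
The right-hand side is $\rho^{-1/150}$. This is where the exponent gap is used.

The function $\bar\partial G$ is supported within distance $2t$ of $Z$. By
\eqref{eq:H-corner} and \eqref{eq:cancel}, the corners and gates contribute
\[
 \lesssim\rho^{-1/3}t^{-4/3}\,t^{5/3+o(1)}=(t/\rho)^{1/3}\rho^{o(1)}.
\]
Near $v_j$, Lemma~\ref{lem:geometry}(iii) and Proposition~\ref{prop:stability}
give
\[
 |\Phi_{-1/3}(P,v)-\Phi_{-1/3}(P,v_j)|
 \lesssim(t/\rho)^{1/12}\rho^{-1/3+o(1)},\qquad |v-v_j|\le2t .
\]
Over these vertices, $\sum|\bar\partial G(v)|\lesssim\rho^{1/3}$. Black
vertices have density $1/2$. By Stokes' formula, $\sum\bar\partial G(v)$ is
therefore $\frac\pi2d_j\varphi'(v_j)^{-1/3}$, with an error
$\lesssim\rho^{1/3}/t$.

Taking real parts in Lemma~\ref{lem:parts}, we conclude that
\[
 \bigl|\re\bigl[d_1(k(P,v_1)-k(P,v_2))\bigr]\bigr|\lesssim\rho^{-1/2400+o(1)} .
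\]
Use both values of $d_1$. Then choose $h$ so that the hidden factor $\rho^{Ch}$
is at most $\rho^{1/4800}$.
\end{proof}

\subsection{Identification of the constant}

\begin{proof}[Proof of Theorem~\ref{thm:observable}]
Take two domains that are regular at scale $\rho$, with polygons $P_1,P_2$.
After a colour-preserving translation and rotation, the polygons coincide
within distance $\ell/4$ of $b$ and have the same vertex $v'$.

Their common part there is a half-disk, up to the step at the gate. Mark it at
the top of its semicircle and at $b$, and view all three domains from $v'$. The
half-disk has $S\ge1/2$. By \eqref{eq:beurling}, the rest of $P_i$ has a
preimage of diameter $O(\eta^{1/2})$. By Lemma~\ref{lem:geometry}, both
polygons are $C\eta^{1/4}$-close to the half-disk. Thus \eqref{eq:k-stability}
gives
\[
 |k(P_1,v')-k(P_2,v')|\le\eta^{1/16}\rho^{o(1)}.
\]

Combine this with \eqref{eq:to-polygon} and Lemma~\ref{lem:constant}. The
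values $k(\Omega,0)$ of all domains regular at scale $\rho$ lie within
$C\rho^{-c}$ of each other. Some domains are regular at both scales $\rho$ and
$2\rho$. Summing over dyadic scales, we find a constant $k_\infty$ such that
\[
 k(\Omega,0)=k_\infty+O(\rho^{-c})
\]
for all domains regular at scale $\rho$. If $\rad\Omega=\rho$ and
$S(\Omega)<\eta^{1/10}$, then $\Phi_{-1/3}(\Omega)$ and $\varphi'(0)^{1/3}$ are
both $O(\rho^{-1/3-c})$, by \eqref{eq:small-gap}, \eqref{eq:cancel} and
\eqref{eq:phi-prime}. This proves the theorem with $k_\infty$ in place of
$\amp$.

To compute $k_\infty$, regard the strip in (I4) as a limit of long lattice
domains. Each exterior arc is formed by two triangles. With positive
probability, a fixed block of rows is crossed by only one strand. Such blocks
screen the two remote ends. Hence $F$ converges as the length tends to
infinity, and the limit is invariant under translation by $2i$.

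The flux of $J$ from left to right across a vertical tile side $e$ is
$J(e)e^{-iW(e)}=F(e)$. By conservation and periodicity, the sum of $F$ over two
consecutive vertical sides is the same on every vertical line. Let $W_0$ be the
lifted direction of the strip. On the line $x=0$, the interface crosses both
sides at $(0,0)$ or neither, in the directions $W_0\pm\pi/2$. The sum is
therefore
\[
 2\cos(\pi/6)\,\widehat p_L\,e^{-iW_0/3}=\sqrt3\,\widehat p_L\,e^{-iW_0/3}.
\]
In the middle of the strip, it is
$2k_\infty(\pi/L)^{1/3}e^{-iW_0/3}+o(L^{-1/3})$. By \eqref{eq:strip-limit},
\[
 k_\infty=\frac{\sqrt3}{2\pi^{1/3}}\cdot\frac{2\pi}{\Gamma(1/3)^2}=\amp .
 \qedhere
\]
\end{proof}

\section{From the observable to the one-arm amplitude}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Constants other than $c$ may depend on $K$. In tile coordinates, the upper half
of $RK$ is rotated and enlarged by $\sqrt2$. Approximate it by a Jordan lattice
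domain $\Omega$. The white arc is a straight segment, half a bond outside the
half-plane. The black arc lies within a bounded distance of the rest of the
boundary. For a white boundary diagonal, $p(x)$ is the probability that the
facing black vertex is connected to the black arc.

Let $1\le t=o(R)$ and $|x|\le t$. Inclusion of domains gives
\begin{equation}\label{eq:sandwich}
 \pi_K^+(R+Ct)\le p(x)\le\pi_K^+(R-Ct).
\end{equation}
On the white arc, $|\varphi'|/\pi$ is the normal derivative of the harmonic
measure of the black arc. The same inclusions give
\begin{equation}\label{eq:phi-K}
 |\varphi'(x)|=\frac{|\varphi_K'(0)|}{\sqrt2R}\bigl(1+O(t/R)\bigr).
\end{equation}

Apply Lemma~\ref{lem:parts} to $G(z)=G_0(z/t)$, where $G_0\ge0$ is a fixed
smooth bump in $\D$ with $G_0(0)=1$. Let $W_0$ be the constant value of $W(x)$
on the white arc. By Theorem~\ref{thm:observable} and \eqref{eq:cancel}, the
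left-hand side equals
\[
 2\amp\int_\Omega\bar\partial G\,(\varphi')^{1/3}+O(t^{2/3-c})
 =-i\amp\,e^{2iW_0/3}\int_{\partial\Omega}G\,|\varphi'|^{1/3}|dz|
 +O(t^{2/3-c}).
\]
Here we used Stokes' formula and \eqref{eq:boundary-phase}. The Taylor error is
$O(1)$. Thus
\[
 \sum_xG(x)p(x)=\amp\int_{\partial\Omega}G\,|\varphi'|^{1/3}|dz|+O(t^{2/3-c}).
\]
The main term has order $tR^{-1/3}$. For $t=R^{1-c/2}$, the relative error is
bounded by a negative power of $R$. The points $x$ have spacing $\sqrt2$. By
\eqref{eq:phi-K}, the $G$-weighted average of $p(x)$ is therefore
\[
 \sqrt2\,\amp\left(\frac{|\varphi_K'(0)|}{\sqrt2R}\right)^{1/3}
 \bigl(1+O(R^{-c'})\bigr).
\]
Together with \eqref{eq:sandwich}, this proves the formula. For the disk,
$\varphi_K(z)=2\log\frac{1+z}{1-z}$.
\end{proof}

\section{From the observable to Cardy's formula}

Let $\Omega$ be a lattice domain. Let $\psi:\Omega\to\Half$ send the midpoints
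of $a,b$ to $0,\infty$, and put $\rho=\dist(\psi^{-1}(i),\partial\Omega)$. The
simple curve $\psi(\gamma)$ is described by the chordal Loewner equation
$\dot g_t=2/(g_t-\xi_t)$. We write $\psi_t=g_t\circ\psi-\xi_t$.

\begin{theorem}\label{thm:driving}
There are universal $c,C$ and a coupling of $\gamma$ with a standard Brownian
motion $B$ such that
\[
 \Pro\Bigl(\sup_{t\le\rho^c}|\xi_t-\sqrt6B_t|>\rho^{-c}\Bigr)\le C\rho^{-c}.
\]
\end{theorem}

\begin{proof}
We follow the martingale method of \cite{LSW2}, which was made quantitative in
\cite{BJK}. Fix a small $h_0>0$, and stop when $t$ or $|\xi_t|$ exceeds
$\rho^{h_0}$.

Before this time, the point $g_t^{-1}(\xi_t+i)$ has imaginary part at least one
and modulus $O(\rho^{h_0})$. Also
$|(g_t^{-1})'(\xi_t+i)|\ge(1+4t)^{-1/2}$. For small $h_0$, Koebe's estimates
give
\begin{equation}\label{eq:inradius}
 |(\psi_t^{-1})'(i)|\ge\rho^{1/2}.
\end{equation}
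By \eqref{eq:beurling}, one lattice step changes $\xi$ by $O(\rho^{-1/4})$ and
$t$ by $O(\rho^{-1/2})$.

Let $\eps=\rho^{-c_1}$ with $c_1$ small. Put $t_0=0$. Let $t_{j+1}$ be the end
of the first lattice step after $t_j$ at which $\Delta t\ge\eps^2$ or
$|\Delta\xi|\ge\eps$, the increments being measured from $t_j$. Given the past
at time $t_j$, choose a black vertex $v$ with
$z=\psi_{t_j}(v)=i+O(\rho^{-1/2})$.

The sequence $\Phi_{-1/3}(\Omega_n,v)$ is a martingale between the two times.
By Theorem~\ref{thm:observable} and the comparison following
Lemma~\ref{lem:geometry}, it equals
\[
 4\amp\bigl(\psi_t'(v)/\psi_t(v)\bigr)^{1/3}\bigl(1+O(\eps^3)\bigr)
\]
at both of them, if $c_1$ is small. The Loewner equation shows that the ratio
of the two main terms is
\[
 1+\frac{\Delta\xi}{3z}+\frac{2\bigl((\Delta\xi)^2-6\Delta t\bigr)}{9z^2}
 +O(\eps^3).
\]
Since $\amp\ne0$ and $z$ is close to $i$, real and imaginary parts give
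\begin{equation}\label{eq:moments}
 \E_j[\Delta\xi]=O(\eps^3),\qquad
 \E_j[(\Delta\xi)^2-6\Delta t]=O(\eps^3).
\end{equation}
Here $\E_j$ denotes expectation given the past. From the first $t_j$ after the
stopping time, replace the increments of $\xi$ by those of an independent
Brownian motion of speed six. Then \eqref{eq:moments} holds for all $j$. Since
$\Delta t+(\Delta\xi)^2\ge\eps^2$, it also gives $\E_j[\Delta t]\ge\eps^2/8$.

Let $M_j$ be the martingale with increments $\Delta\xi-\E_j[\Delta\xi]$. The
Skorokhod embedding gives $M_j=\sqrt6B_{s_j}$. The increment $\Delta s$ has
conditional mean $\E_j[\Delta t]+O(\eps^3)$ and conditional second moment
$O(\eps^4)$. Take $N=\lfloor\eps^{-9/4}\rfloor$. By Doob's inequality, with
probability at least $1-C\eps^{1/4}$,
\[
 \max_{j\le N}\bigl(|s_j-t_j|+|M_j-\xi_{t_j}|\bigr)\le C\eps^{3/4},
 \qquad t_N\ge c\eps^{-1/4}.
\]
The modulus of continuity of $B$ now gives $|\xi_t-\sqrt6B_t|\le C\eps^{1/3}$
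for $t\le t_N$, with an exceptional probability of the same order. For small
$c$, the stopping time then exceeds $\rho^c$ except with probability
$C\rho^{-c}$. Thus the replacement does not affect the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cardy}]
We may assume that $d$ is large. Let $z\in P$ be the preimage of $i$ under the
map in the statement, and put $\rho_0=\dist(z,\partial P)$.

Suppose first that $\rho_0<d^{1/2}$. The arc $I$ has harmonic measure $1/2$
from $z$. By the Beurling estimate, it comes within $C\rho_0$ of $z$. Hence
$\dist(z,J)\ge d/2$ and $\lambda\le Cd^{-1/4}$. The two complementary arcs then
have harmonic measure at least $1/5$ each. They are joined by a crosscut within
distance $C\rho_0$ of $z$. A path from $I$ to $J$ meets this crosscut and has
diameter at least $d$. By RSW, its probability is $O(d^{-c})$. So is
$\Pi(\lambda)$.

Now suppose that $\rho_0\ge d^{1/2}$. Let $\Omega$ be the lattice domain whose
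black arc is $I$ and whose white arc runs half a bond outside the rest of
$\partial P$. Normalize $\psi$ so that the part of the white arc facing $J$
goes to $[x,1]$. The polygon is obtained from $\Omega$ by removing pieces of
bounded diameter attached to $\partial\Omega$. Lemma~\ref{lem:geometry} gives
$\rho\asymp\rho_0$ and $1-x=\lambda+O(\rho^{-1/4})$. Since $\Pi$ is H\"older
continuous, it suffices to show that the crossing event $H$ satisfies
\begin{equation}\label{eq:goal}
 \Pro(H)=\Pi(1-x)+O(\rho^{-c}).
\end{equation}

If $H$ occurs, a black free path joins the black arc to a vertex adjacent to
$[x,1]$. If it fails, a white free path joins $(0,x]$ to $[1,\infty)$. Let
$\eps=\rho^{-c_2}$, where $c_2$ is small enough for Theorem~\ref{thm:driving}
and satisfies $c_2<\min\{h_0,1/10\}$. If $x\le\eps^{1/4}$, then
\eqref{eq:goal} follows from Lemma~\ref{lem:rsw}. We assume that
$x>\eps^{1/4}$.

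Put $X_t=g_t(x)-\xi_t$ and $Y_t=g_t(1)-\xi_t$. Let $\widetilde X,\widetilde Y$
be the corresponding processes driven by $\sqrt6B$. As long as $X$ and
$\widetilde X$ are positive,
\[
 \frac d{dt}\bigl(g_t(x)-\widetilde g_t(x)\bigr)
 =-\frac2{X_t\widetilde X_t}
 \Bigl(g_t(x)-\widetilde g_t(x)-\bigl(\xi_t-\sqrt6B_t\bigr)\Bigr).
\]
On the good event of Theorem~\ref{thm:driving}, it follows that
$|X-\widetilde X|\le2\eps$ at these times, for $t\le1/\eps$. The same holds for
$|Y-\widetilde Y|$.

Let $Z=\log((\widetilde Y-\widetilde X)/\widetilde X)$, and use the time
$d\sigma=dt/\widetilde X^2$. For a Brownian motion $B'$, It\^o's formula gives
\[
 d\log\widetilde X=-d\sigma-\sqrt6\,dB',\qquad
 dZ=\tanh(Z/2)\,d\sigma+\sqrt6\,dB' .
\]
It also shows that $e^{\sigma/12}\cosh(Z/2)^{-1/3}$ is a supermartingale and
that $\Pi(e^Z/(1+e^Z))$ is a bounded martingale. Consequently $|Z|\to\infty$,
and
\[
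 \Pro(Z\to+\infty)=\Pi(1-x).
\]

Put $\sigma_0=\frac1{10}\log(1/\eps)$. Outside an event of probability
$O(\eps^c)$, the following statements hold.
\begin{enumerate}\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\cosh(Z/2)\ge e^{\sigma_0/8}$ for all $\sigma\ge\sigma_0$.
\item $\widetilde X>2\eps^{1/2}$ for all $\sigma\le\sigma_0$.
\item $\widetilde X$ reaches zero before the capacity time $1/\eps$, and
$\sqrt6|B|\le\frac12\rho^{h_0}$ up to that time.
\end{enumerate}
The first is the maximal inequality for the supermartingale. The second is a
Gaussian estimate. The third follows from a Gaussian estimate and the
polynomial tail of the hitting time of a Bessel process of dimension $5/3$.

Let $\tau$ be the end of the first lattice step at which $X\le\eps^{1/2}$. On
the good events, $\tau\le1/\eps$, the bound \eqref{eq:inradius} holds up to
$\tau$, and $X_\tau\asymp\eps^{1/2}$. By (a) and (b),
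\begin{equation}\label{eq:dichotomy}
 \frac{X_\tau}{Y_\tau}\le C\eps^c\ \text{ if }Z\to+\infty,\qquad
 \frac{Y_\tau-X_\tau}{X_\tau}\le C\eps^c\ \text{ if }Z\to-\infty .
\end{equation}
By time $\tau$, the interface has not crossed a tile side touching
$[x,\infty)$. Such a crossing would give $X=O(\rho^{-1/4})$.

View the remaining lattice domain from $\psi_\tau^{-1}(iX_\tau)$. By
\eqref{eq:inradius} and Koebe's estimates, its radius is at least
$c\eps\rho^{1/2}\ge\rho^{1/4}$. In the first case of \eqref{eq:dichotomy}, the
failure of $H$ requires a white free path from $[Y_\tau,\infty)$ to
$(0,X_\tau]$. In the second case, $H$ requires a black free path from a vertex
adjacent to $[X_\tau,Y_\tau]$ to the black arc. In the disk coordinate, either
path goes from a set of diameter $O(\rho^{-c})$ at the boundary to a distance
of order one. By Lemmas~\ref{lem:geometry} and~\ref{lem:rsw}, its conditional
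probability is $O(\rho^{-c})$.

The two inequalities in \eqref{eq:dichotomy} are determined by the explored
interface. Therefore, outside an event of probability $O(\rho^{-c})$, the
conditional probability of $H$ given this interface is
$\mathbf 1_{\{Z\to+\infty\}}+O(\rho^{-c})$. Taking expectations proves
\eqref{eq:goal}.
\end{proof}

\end{document}
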